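\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\A{\mathcal{A}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\cO{\mathcal{O}}
\def\m{\mathfrak{m}}
\def\Arf{\operatorname{Arf}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\Ker{\operatorname{Ker}}
\def\area{\operatorname{area}}
\def\inte{\operatorname{int}}

\begin{document}

\title[Iterated Bing doubles and Arf invariants]
{Iterated Bing doubles, Arf invariants, and filtrations of link concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
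We show that the $n$th iterated Bing double of a knot $K$ is $(n)$-solvable if and only if $K$ has Arf invariant zero, and is $(n.5)$-solvable if and only if $K$ is algebraically slice. This gives the exact depth, in the Cochran-Orr-Teichner filtration, of the iterated Bing doubles of every knot that is not algebraically slice. We also prove the following: (1)~There are 2-torsion boundary links in every half step of the filtration from height $0.5$ on. (2)~For every $n$, some two-component boundary link is $(n.5)$-solvable but not $(n+1)$-solvable. (3)~A boundary link whose components have Arf invariant zero bounds Whitney towers of all orders. Hence the higher-order Arf invariants of Conant, Schneiderman, and Teichner vanish, contrary to their conjecture.
\end{abstract}

\maketitle

\section{Introduction and main results}

In this paper we measure how close an iterated Bing double is to being slice. We use two scales. The first is the solvable filtration $\{\F_{(h)}\}$, $h\in\frac12\Z_{\ge0}$, of Cochran, Orr, and Teichner \cite{COT03}, which is modelled on the derived series. The second is the filtration by the order of Whitney towers \cite{CST12}, which is modelled on the lower central series. It turns out that the Arf invariant of a knot survives Bing doubling on the first scale and disappears on the second.

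Our starting point is the work of Cha \cite{Cha10}. Using intersection form defects of iterated $p$-covers, he proved that the iterated Bing doubles $BD_n(K)$ of certain amphichiral knots, among them the figure eight knot, are not slice. He deduced that torsion occurs at arbitrary depth in the solvable filtration. We replace his estimates of that depth by exact values.

Manifolds are oriented and topological, and submanifolds are locally flat. We use transversality in dimension four as in \cite[Section 9.5]{FQ}. We write $\Z_2$ for $\Z/2\Z$ and $\Z_{(2)}$ for the localization of $\Z$ at~$2$.

\subsection{Solvability of iterated Bing doubles}

Cha's amphichiral examples were shown not to be $(n+2)$-solvable in \cite{Cha10}, and this was improved to $n+1.5$ in \cite{Cha09}. Signatures of $K$ obstruct $(n.5)$-solvability of $BD_n(K)$ \cite{CH08, Cha09, Har08}, but they vanish for torsion knots. Under the stronger hypothesis that $BD_n(K)$ is slice, $K$ is known to be algebraically slice. This is due to Cha, Livingston, and Ruberman \cite{CLR} for $n=1$, and to Cha and Kim \cite{CK} in general; see also \cite{VC}. Our main result is the following.

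\begin{theorem}\label{thm:main}
Let $K$ be any knot and let $n\ge1$.
\begin{enumerate}
\item $BD_n(K)$ is $(n-0.5)$-solvable.
\item $BD_n(K)$ is $(n)$-solvable if and only if $\Arf(K)=0$.
\item $BD_n(K)$ is $(n.5)$-solvable if and only if $K$ is algebraically slice.
\end{enumerate}
\end{theorem}

Part (1) is due to Otto \cite[Propositions 4.6 and 4.7]{Otto}, and the ``if'' directions are also known \cite{COT04, CHL08, Otto}. The two ``only if'' directions are the new content. Part (3) combines Cha's towers with an algebraic idea from \cite{CLR}. Part (2) needs a different kind of obstruction, which we obtain from the codimension two Arf invariant of a surgery problem over $\Z^2$.

A knot is $(0)$-solvable exactly when its Arf invariant vanishes, and $(0.5)$-solvable exactly when it is algebraically slice \cite{COT03}. So Theorem~\ref{thm:main} says that
\[
BD_n(K)\in\F_{(n+h)} \iff K\in\F_{(h)}
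\]
for $h=0$ and $h=0.5$. We do not settle this equivalence for $h\ge1$, nor the question whether $K$ must be slice when $BD_n(K)$ is slice.

\subsection{Torsion and half steps in the Cochran-Orr-Teichner filtration}

As in \cite{Cha10}, a link is \emph{2-torsion} if a connected sum of two copies of it is slice for some choice of disk basings. Theorem~1.8 of \cite{Cha10} provides 2-torsion links in $\F_{(n)}$ that are not in $\F_{(n+2)}$. Cochran, Harvey, and Leidy later found 2-torsion knots in $\F_{(n)}$ that are not in $\F_{(n.5)}$ \cite{CHL11}. Theorem~\ref{thm:main} reaches the other half steps as well.

\begin{corollary}\label{cor:torsion}
Let $h\in\frac12\Z$, $h\ge0.5$, and $n=\lceil h\rceil$. There are infinitely many amphichiral knots $K$ for which $BD_n(K)$ is a 2-torsion boundary link that is $(h)$-solvable but not $(h+0.5)$-solvable. In particular, the $n$th iterated Bing double of the figure eight knot is $(n-0.5)$-solvable but not $(n)$-solvable.
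\end{corollary}

Little has been known about the step from $\F_{(n.5)}$ to $\F_{(n+1)}$. Otto \cite{Otto} showed that it is nontrivial for links with at least $3\cdot2^{n+1}$ components. Her obstruction is a Milnor invariant, so it vanishes on boundary links. For knots the problem is open, and Davis, Martin, Otto, and Park \cite{DMOP} proved that every $(0.5)$-solvable knot of genus one is $(1)$-solvable. We settle it for every number of components other than one.

\begin{theorem}\label{thm:half}
For every $n\ge0$ and $m\ge2$, there is an $m$-component boundary link which is $(n.5)$-solvable but not $(n+1)$-solvable.
\end{theorem}

\subsection{Whitney towers and higher-order Arf invariants}

Conant, Schneiderman, and Teichner \cite{CST12, CST14} classified the links that bound twisted Whitney towers of a given order in the 4-ball. Their classification uses Milnor invariants and a sequence of invariants $\Arf_k$, where $\Arf_1$ records the Arf invariants of the components. They conjectured that each $\Arf_k$ is an isomorphism onto $\Z_2\otimes\mathsf L_k$, where $\mathsf L_k$ is the degree $k$ part of a free Lie algebra \cite[Conjecture 1.17]{CST12}; see also \cite{Sch20}. The first open case asserts that the Bing double of the figure eight knot bounds no twisted Whitney tower of order~$7$. They cited Cha's theorem as evidence. We show that the conjecture is false.

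\begin{theorem}\label{thm:grope}
Suppose $L$ is a boundary link whose components have Arf invariant zero. Then $L$ bounds disjointly embedded framed gropes of every class in $B^4$, and framed Whitney towers of every order. In particular this holds for $BD_n(K)$, for every knot $K$ and every $n\ge1$.
\end{theorem}

For knots, Theorem~\ref{thm:grope} is due to Schneiderman \cite{Sch05}.

\begin{corollary}\label{cor:arf}
The invariants $\Arf_k$ are trivial for all $k\ge2$. A zero-framed link bounds a twisted Whitney tower of order $n$ in $B^4$ if and only if its Milnor invariants of length at most $n+1$ vanish and, when $n\ge3$, its components have Arf invariant zero.
\end{corollary}

The proofs of these two statements are in Section~\ref{sec:grope}, which is independent of the other sections.

\section{Infection, solutions, and 2-covers}\label{sec:covers}

\subsection{Infected manifolds}\label{subsec:infection}

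Let $X$ be a finite connected graph, $V$ a 4-dimensional 1-handlebody with spine $X$, and $M_0=\partial V$. Let $\eta_1,\dots,\eta_k$ be disjoint oriented framed circles in $M_0$, with tubular neighborhoods $N_j$. Fix a knot $K$. Replace each $N_j$ by a copy $E_j$ of the exterior of $K$, so that the meridian of $K$ is the framed parallel of $\eta_j$ and the longitude of $K$ is the meridian of $\eta_j$. We call the result $M$ an \emph{infected manifold over $X$}.

Push $X$ into $M_0-\bigcup N_j$, so that $X\subset M$. There is a degree one map $M\to M_0$ collapsing each $E_j$ onto $N_j$. It is a homology equivalence for every coefficient system on $M_0$ on which the $\eta_j$ act trivially. The composite
\[
g\colon M\longrightarrow M_0\subset V\simeq X
\]
is a left homotopy inverse of the inclusion. In particular $H_1(X)\cong H_1(M)$.

Let $U$ be a trivial link of $m$ components, and let $F=\pi_1(S^3-U)$. Let $\eta\subset S^3-U$ be a curve which is unknotted in $S^3$ and represents an element of $[F,F]$. Infection by $K$ along $\eta$, with the zero framing, turns $U$ into a boundary link $U(\eta,K)$. Its zero-surgery manifold is an infected manifold over a wedge of $m$ circles.

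We will use the \emph{trace} $\E$ of $K$, which is $B^4$ with a zero-framed 2-handle attached along $K$. Its boundary $M_K$ is the union of the exterior of $K$ and a solid torus. Gluing this solid torus to $N_j$ attaches $\E$ to any 4-manifold bounded by $M_0$, and performs the infection on the boundary.

Let $s\subset\inte\E$ be a capped-off Seifert surface. It has a neighborhood $s\times D^2$ and meets the cocore of the 2-handle once. The map $M_K\to S^1$ that generates $H^1(M_K)$ extends over $\E-\inte(s\times D^2)$, restricting to the projection on $s\times S^1$ (see \cite[Appendix]{Cha10}). A fiber of this extension is a spin bordism from $s$ to a capped-off Seifert surface in $M_K$. So the spin surface $s$ has Arf invariant $\Arf(K)$.

\subsection{Solutions}

Let $W$ be a compact connected spin 4-manifold with boundary $M$, and write $\pi=\pi_1(W)$. Let $\lambda_j$ be the intersection form with coefficients in $\Z[\pi/\pi^{(j)}]$. For $h\in\frac12\Z_{\ge0}$, consider classes
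\begin{equation}\label{eq:classes}
\begin{gathered}
\ell_1,\dots,\ell_r\in H_2(W;\Z[\pi/\pi^{(\lceil h\rceil)}]),\qquad
d_1,\dots,d_r\in H_2(W;\Z[\pi/\pi^{(\lfloor h\rfloor)}]),\\
\lambda_{\lceil h\rceil}(\ell_i,\ell_j)=0,\qquad
\lambda_{\lfloor h\rfloor}(\ell_i,d_j)=\delta_{ij}.
\end{gathered}
\end{equation}
Following \cite{COT03}, $W$ is an \emph{$(h)$-solution} if $H_1(M)\cong H_1(W)$ and there are such classes with $2r=b_2(W)$ and with the self-intersection form vanishing on the $\ell_i$. A link is \emph{$(h)$-solvable} if its zero-surgery manifold has an $(h)$-solution.

The next proposition is essentially known \cite{COT04, CHL08, Otto}.

\begin{proposition}\label{prop:exist}
Suppose $\eta\in F^{(n)}$ with $n\ge1$. Then $U(\eta,K)$ is $(n-0.5)$-solvable. If $K$ is $(h)$-solvable, then $U(\eta,K)$ is $(n+h)$-solvable.
\end{proposition}

\begin{proof}
Let $W=V\cup\E$. Then $H_1(M)\cong H_1(W)$, and $H_2(W)$ has a basis $s,d$, where $d$ is the union of the cocore and a surface in $V$ bounded by $\eta$. The intersection form is hyperbolic, so $W$ is spin. The surface $s$ is embedded with trivial normal bundle and lifts to the universal cover, since $\E$ is simply connected. We can choose $d$ so that its fundamental group maps into $\pi^{(n-1)}$, and it meets $s$ once. Thus $W$ is an $(n-0.5)$-solution.

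For the second claim, use an $(h)$-solution $W_K$ of $M_K$ in place of $\E$. Then $H_1(M)\cong H_1(W)$ and $H_2(W)\cong H_2(W_K)$, and $W$ is spin because its form is even. The image of $\pi_1(W_K)$ in $\pi/\pi^{(n)}$ is solvable. It is also perfect, because the meridian of $K$ is $\eta$. So it is trivial, and $\pi_1(W_K)^{(j)}$ maps into $\pi^{(n+j)}$ for all $j$. The classes for $W_K$ therefore make $W$ an $(n+h)$-solution.
\end{proof}

For the obstructions we need a weaker notion which passes to covers.

\begin{definition}
Let $M$ be an infected manifold over $X$. A spin manifold $W$ as above is a \emph{mod $2$ $(h)$-solution} if:
\begin{enumerate}
\item[(S1)] $H_1(M;\Z_2)\to H_1(W;\Z_2)$ is an isomorphism;
\item[(S2)] there are classes as in \eqref{eq:classes} with $2r=\dim H_2(W;\Z_2)$;
\item[(S3)] the spin structure on each $E_j$ is the one that extends over $S^3$.
\end{enumerate}
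\end{definition}

An $(h)$-solution for $U(\eta,K)$ is a mod $2$ $(h)$-solution. For (S2), note that $H_1(W)$ is free and $H^3(W)\cong H_1(W,M)=0$, so that $H_2(W)$ is free. For (S3), note that the meridian of $K$ bounds a surface in $M-\inte E_1$, so it inherits the bounding spin structure from the torus $\partial E_1$.

\begin{lemma}\label{lem:local}
Let $W$ be a mod $2$ $(h)$-solution. Let $\Z\pi\to\cO$ be a homomorphism to a commutative local ring whose residue field is $\Z_2$ or $\Q$, with $\pi$ acting trivially on the residue field. Then $C_*(W,X;\cO)$ is chain equivalent to a free module of rank $2r$ concentrated in degree two. Any lifts of the images of the $\ell_i$ and $d_i$ over the residue field form a basis. Moreover $H_1(X;\Z_{(2)})\cong H_1(W;\Z_{(2)})$.
\end{lemma}

\begin{proof}
By (S1) and duality, $H_*(W,X;\Z_2)$ is concentrated in degree two, where it equals $H_2(W;\Z_2)$. The $\ell_i$ and $d_i$ are a basis, since their intersection matrix is invertible. A finite free complex over a local ring is chain equivalent to one whose differentials vanish over the residue field. This proves the first two claims for residue field $\Z_2$.

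Taking $\cO=\Z_{(2)}$ shows that $H_*(W,X;\Q)$ is concentrated in degree two with the same basis, so the argument also applies to residue field $\Q$. Finally, the basis of $H_2(W,X;\Z_{(2)})$ comes from $H_2(W)$. This gives the last claim.
\end{proof}

In particular, every class in $H^1(M;\Z)$ has an odd multiple that extends over $W$.

\subsection{Passing to a cover}

The following is a variant of Cha's covering results for solutions \cite[Section 8]{Cha10}, \cite[Theorem 3.5]{Cha09}.

\begin{lemma}\label{lem:cover}
Suppose $M$ has a mod $2$ $(h)$-solution with $h\ge1.5$. Let $\pi_1(X)\to\Gamma$ be a surjection onto a finite abelian $2$-group that kills every $\eta_j$, and let $X'$ and $M'$ be the associated covers. Then $M'$ is an infected manifold over $X'$, whose infection curves are all the lifts of the $\eta_j$, and $M'$ has a mod $2$ $(h-1)$-solution.
\end{lemma}

\begin{proof}
Each $E_j$ lifts homeomorphically, which gives the first claim. By Lemma~\ref{lem:local} the map to $\Gamma$ extends over $\pi$. Let $W'$ be the associated cover and $\pi'=\pi_1(W')$. It inherits (S3). Lemma~\ref{lem:local} with $\cO=\Z_2[\Gamma]$ shows that $H_*(W',X';\Z_2)$ is concentrated in degree two and has dimension $2r|\Gamma|$.

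We have $\pi^{(j+1)}\subset(\pi')^{(j)}$ for all $j$. Translate the $\ell_i$ and $d_i$ by coset representatives of $\pi'$ in $\pi$, and project them to the corresponding covers of $W'$. This gives $r|\Gamma|$ pairs satisfying \eqref{eq:classes} for $W'$ and $h-1$. They are independent in $H_2(W';\Z_2)$, which is a subspace of $H_2(W',X';\Z_2)$. So these two spaces coincide, and (S1) and (S2) follow.
\end{proof}

\section{Intersection form defects and algebraic concordance}

Let $L^0(\Q(t))$ be the Witt group of hermitian forms over $\Q(t)$, with involution $t\mapsto t^{-1}$. For a Seifert matrix $A$ of $K$, put
\[
A(t)=(1-t)A+(1-t^{-1})A^T.
\]
Define $\alpha(k)=[A(t^k)]\in L^0(\Q(t))$ for $k\ne0$, and $\alpha(0)=0$.

\begin{proposition}\label{prop:witt}
Suppose an infected manifold $M$ over $X$ has a mod $2$ $(0.5)$-solution $W$. Then $\sum_j\alpha(\psi(\eta_j))=0$ for every homomorphism $\psi\colon\pi_1(X)\to\Z$.
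\end{proposition}

\begin{proof}
We use the defect $\lambda(M,\psi)\in L^0(\Q(t))$ of \cite[Definition 2.2]{Cha10}. For any 4-manifold bounded by $M$ over $\Z$, it is the Witt class of the nonsingular part of the $\Q(t)$-intersection form, minus that of the ordinary form. It vanishes for $M_0$ and is additive under infection \cite[Lemmas 4.2 and 4.3]{Cha10}. For $M_K$ with the meridian sent to $t^k$, it is $\alpha(k)$. This is the standard computation with a pushed-in Seifert surface; see \cite[Appendix]{Cha10}, with $t^k$ in place of a root of unity. Therefore
\[
\lambda(M,\psi)=\sum_j\alpha(\psi(\eta_j)).
\]

Choose an odd $c>0$ such that $c\psi$ extends over $W$. We claim that $\lambda(M,c\psi)=0$. The ordinary signature of $W$ is zero, because the $\ell_i$ span a Lagrangian.

Let $\cO$ be the localization of $\Q[t^{\pm1}]$ at $t-1$. By Lemma~\ref{lem:local}, $H_2(W,X;\cO)$ has a basis consisting of the $\ell_i$ and lifts $\tilde d_i$ of the $d_i$. Absolute classes pair with classes in $H_2(W,X;\cO)$, through $H_2(W,M;\cO)$. The matrix pairing the $\ell_i$ with the $\tilde d_j$ is the identity modulo $t-1$, so it is invertible. Hence an element of $H_2(W,X;\Q(t))$ is orthogonal to all the $\ell_i$ exactly when it lies in their span.

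It follows that this span is its own annihilator in the subspace $H_2(W;\Q(t))$. So it contains the radical and maps onto a Lagrangian of the nonsingular part. This proves the claim.

The class $\lambda(M,c\psi)$ is obtained from $\lambda(M,\psi)$ by substituting $t^c$ for $t$. This substitution is injective on $L^0(\Q(t))$. Indeed, a hermitian form is hyperbolic if and only if its trace form over the fixed field is, and the extension of fixed fields has odd degree $c$, so Springer's theorem applies \cite{Scharlau}. Thus $\lambda(M,\psi)=0$.
\end{proof}

Relations of the following kind were first exploited in \cite{CLR}.

\begin{lemma}\label{lem:algebra}
If $\alpha(k)+\alpha(1)+\alpha(-k-1)=0$ for all $k\ge0$, then $K$ is algebraically slice.
\end{lemma}

\begin{proof}
A hermitian form can be diagonalized with entries fixed by the involution, so $\alpha(-k)=\alpha(k)$. Comparing consecutive relations gives $\alpha(k+2)=\alpha(k)$. Hence $\alpha(k)=\alpha(1)$ for all odd $k>0$.

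Let $q(t)$ be a symmetric irreducible factor of the Alexander polynomial $\Delta_K$. A hermitian matrix over $\Q[t^{\pm1}]$ with nonzero determinant presents a linking form. The Witt class of the $q$-primary part of that form depends only on the class of the matrix in $L^0(\Q(t))$. For $A(t)$, this $q$-primary part is that of the rational Blanchfield form of $K$.

Let $\omega$ be a root of $q$. There is an odd $k>0$ with $\omega^k\ne1$ and $\Delta_K(\omega^k)\ne0$. If $\omega$ is not a root of unity, any large odd $k$ works. Otherwise $\omega\ne1$, and we can choose an odd $k$ for which $\omega^k$ has prime power order greater than one. Such a root of unity is not a root of $\Delta_K$, because $\Delta_K(1)=\pm1$.

Up to a unit, $\det A(t)$ is a power of $t-1$ times $\Delta_K(t)$. So $q$ does not divide $\det A(t^k)$. Since $\alpha(1)=\alpha(k)$, the $q$-primary part of the Blanchfield form is Witt trivial. The parts belonging to non-symmetric factors are always metabolic. Thus the rational Blanchfield form is Witt trivial, which is equivalent to $K$ being algebraically slice \cite{Kea, Lev}.
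\end{proof}

\section{A codimension two Arf invariant}\label{sec:arf}

Let $x,y\in H^1(X;\Z)$. For a null-homologous loop $\eta=\prod_i[a_i,b_i]$ in $X$, define
\[
\area(\eta)=\sum_i\big(x(a_i)y(b_i)-y(a_i)x(b_i)\big).
\]
Represent $(x,y)$ by a map $X\to T^2$ that misses a point $p$. Then $\area(\eta)$ is the algebraic number of times a null-homotopy of $\eta$ in $T^2$ passes over $p$. To see this, cap off the null-homotopy with a surface mapping to $X$ and compute the degree. This section proves the following.

\begin{proposition}\label{prop:arf}
Suppose an infected manifold $M$ over $X$ has a mod $2$ $(1)$-solution $W$. Suppose all the $\eta_j$ are null-homologous, and $\sum_j\area(\eta_j)$ is odd for some $x,y\in H^1(X;\Z)$. Then $\Arf(K)=0$.
\end{proposition}

We will close up $W$ to a surgery problem over $T^2\times S^2$. Its codimension two Arf invariant is $\Arf(K)$, while the duals $d_i$ force its surgery obstruction to vanish.

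Replacing $x$ and $y$ by odd multiples, we may assume that they extend over $W$. The image of $(x,y)\colon\pi\to\Z^2$ has finite index, and this index divides the total area. Replace $\Z^2$ by the image. We obtain a map $f\colon W\to T^2$ which is onto on fundamental groups, and the total area is still odd.

Choose a small disk $D\subset T^2$ centered at $p$. After a homotopy, we may assume that $f|_M=f_X\circ g$ for a map $f_X\colon X\to T^2-D$, and that $f^{-1}(D)=\Sigma\times D$. Here $\Sigma=f^{-1}(p)$ is a closed surface, possibly disconnected. It has a spin structure, given by that of $W$ and its normal framing.

Put $\Lambda=\Z[\Z^2]$ and $R=\Z_2[\Z^2]$. Tildes will denote $\Z^2$-covers. The classes $\ell_i$ and $d_i$ are defined with coefficients in $\Lambda$, and hence in $R$.

\subsection{The fiber of the map to the torus}

Let $\theta$ generate $H^2(T^2;\Lambda)=H^2_c(\R^2)\cong\Z$.

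\begin{lemma}\label{lem:odd}
The class $f^*\theta\in H^2(W;\Lambda)$ has odd order.
\end{lemma}

\begin{proof}
Let $\m$ be the kernel of the augmentation $\Lambda\to\Z_2$, and let $\cO=\Lambda_\m$. By Lemma~\ref{lem:local}, a class in $H^2(W,X;\cO)$ is determined by its values on the $\ell_i$ and $d_i$. Since $X$ is a graph, this group maps onto $H^2(W;\cO)$. The class $f^*\theta$ vanishes on $H_2(W;\Lambda)$, because $H_2(T^2;\Lambda)=0$. So $f^*\theta$ is zero in $H^2(W;\cO)=H^2(W;\Lambda)_\m$.

Thus $f^*\theta$ is killed by some $\delta\in\Lambda-\m$. The element $\delta$ acts on $\theta$ by its integer augmentation, which is odd.
\end{proof}

\begin{lemma}\label{lem:fiber}
$\Arf(\Sigma)=0$.
\end{lemma}

\begin{proof}
Fix a lift $\tilde p\in\R^2$ of $p$. Let $\Sigma_0\subset\widetilde W$ be its inverse image, a copy of $\Sigma$. In $H^2(W;\Lambda)=H^2_c(\widetilde W)$, the class $f^*\theta$ is the image of the Thom class of $\Sigma_0$. Let $c$ be its order, which is odd, and let $P=\widetilde W-\inte(\Sigma_0\times D)$. By the exact sequence of the pair $(\widetilde W,P)$, there is a class $u\in H^1_c(P)$ with
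\[
u|_{\Sigma_0\times S^1}=(w,c)\in H^1(\Sigma_0)\oplus H^0(\Sigma_0)
\]
for some $w$. A compact 3-manifold dual to $u$ is a spin bordism between a surface dual to $(w,c)$ in $\Sigma_0\times S^1$ and a closed surface dual to $u|_{\widetilde M}$. We compute the Arf invariants of these two surfaces.

Since the $\eta_j$ are trivial in $\Z^2$, the map $g$ induces $H^1_c(\widetilde X)\cong H^1_c(\widetilde M)$. So $u|_{\widetilde M}$ is pulled back from $\widetilde X$, and is dual to a disjoint union of lifts of regular fibers of $g$. Each such fiber is dual to a class in $H^1(M)$, an odd multiple of which extends over $W$. Hence each has Arf invariant zero. So the second surface has Arf invariant zero.

Now take a generic arc in $\R^2$ that starts on the boundary of the lift of $D$ around $\tilde p$, stays outside that disk, and ends at a distant lift of $p$. Its inverse image in $P$ is a compact spin 3-manifold. The boundary consists of a parallel copy of $\Sigma_0$, a distant lift of $\Sigma$, and some lifts of fibers of $g$. The class $u$ restricts to $w$ on the first of these. It restricts to zero on the second because it has compact support, and on the rest because it is pulled back from $\widetilde X$.

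Thus $(\Sigma_0,w)$ is spin bordant over $S^1$ to a pair $(\Sigma',0)$. Consequently $(\Sigma_0\times S^1,(w,c))$ is spin bordant over $S^1$ to $(\Sigma'\times S^1,(0,c))$. The class $(0,c)$ is dual to $c$ copies of $\Sigma'$. So the first surface has Arf invariant $c\Arf(\Sigma')=\Arf(\Sigma)$.
\end{proof}

\subsection{The Alexander module of a solution}

The next lemma is the main algebraic use of the duals $d_i$.

\begin{lemma}\label{lem:pd}
The $R$-module $B=H_1(W,M;R)$ is torsion and has projective dimension at most one.
\end{lemma}

\begin{proof}
We have $B\cong H_1(W,X;R)$, since $H_i(M,X;R)=0$ for $i\le1$. Apply Lemma~\ref{lem:local} to the localization of $R$ at its augmentation ideal. It shows that $B$ is torsion. It also shows that $H_2(W;R)$ and $H_2(W,X;R)$ are spanned by the $\ell_i$ and $d_i$ up to torsion quotients.

We first prove that $\A=H_1(W;R)$ has no nonzero finite submodule. For an $R$-module $Q$, consider the spectral sequence of the cover $\widetilde W\to W$,
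\[
E_2^{a,b}(Q)=H^a\big(\Z^2;\Hom_{\Z_2}(H_b(\widetilde W;\Z_2),Q)\big)\Longrightarrow H^{a+b}(W;Q).
\]
It is multiplicative for tensor products over $\Z_2$ with the diagonal action. We make two observations.

\begin{enumerate}
\item[(a)] Let $\theta$ also denote the generator of $E_2^{2,0}(R)=\Z_2$. By Lemma~\ref{lem:odd} it dies in $H^2(W;R)$. So $\theta=d_2\varphi$ for some $\varphi\in E_2^{0,1}(R)=\Hom_R(\A,R)$.
\item[(b)] If $Q$ is free, then $d_2$ vanishes on $E_2^{0,2}(Q)=\Hom_R(H_2(W;R),Q)$. Indeed, a homomorphism to $Q$ is determined by its values on the $\ell_i$ and $d_i$. Their intersection matrix over $R$ is invertible, so arbitrary values are realized by $Q$-linear combinations of their Poincar\'e duals. Hence $H^2(W;Q)\to E_2^{0,2}(Q)$ is onto.
\end{enumerate}

Let $\iota\in E_2^{0,1}(\A)$ be the identity map of $\A$. The module $R\otimes\A$, with the diagonal action, is free. By (a), (b), and the Leibniz rule,
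\[
0=d_2(\varphi\cdot\iota)=\theta\cdot\iota+\varphi\cdot d_2\iota
\quad\text{in } H^2\big(\Z^2;\Hom_{\Z_2}(\A,R\otimes\A)\big).
\]
Let $N\subset\A$ be a finite submodule, and restrict this equation to $N$. Since $R$ is torsion free, $\varphi|_N=0$, and the second term disappears. With $\mathcal V=\Hom_{\Z_2}(N,\A)$, we obtain
\[
\theta\cdot(\iota|_N)=0\quad\text{in } H^2(\Z^2;R\otimes\mathcal V).
\]
Poincar\'e duality for $T^2$ identifies this group with the coinvariants of $R\otimes\mathcal V$, that is, with $\mathcal V$. Under this identification $\theta\cdot v$ corresponds to $v$, for invariant $v$. So the inclusion $\iota|_N$ is zero, and $N=0$.

Choose a basepoint $*\in X$. The module $H_1(W,*;R)$ is an extension of an ideal of $R$ by $\A$, so it too has no nonzero finite submodule. There is an exact sequence
\[
0\to H_1(X,*;R)\to H_1(W,*;R)\to B\to0.
\]
Here the module on the left is free. The first map is injective because its kernel is a quotient of $H_2(W,X;R)/H_2(W;R)$, which is torsion.

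The ring $R$ is regular, and each maximal ideal $\mathfrak n$ has height two and finite residue field. Hence $\Ext^1_R(R/\mathfrak n,R)=0$, and the sequence gives $\Hom_R(R/\mathfrak n,B)=0$. The Auslander-Buchsbaum formula now gives the bound on projective dimension.
\end{proof}

\subsection{A surgery problem over $T^2\times S^2$}

We need the following two facts.

\begin{enumerate}
\item[(F1)] For a degree one normal map $Y\to T^2\times S^2$ of closed 4-manifolds, the surgery obstruction lies in $L_4(\Lambda)\cong\Z\oplus\Z_2$. Its coordinates are the signature of $Y$ divided by eight and the Arf invariant of the transverse inverse image of $p\times S^2$ \cite{Sha}, \cite[Chapter 13]{Wall}.
\item[(F2)] For $C=\Z$ and $C=\Z_2$ there are decompositions
\[
L_4(C[\Z^2])\cong L_4(C)\oplus L_3(C)^2\oplus L_2(C),
\]
natural in $C$, whose first summand consists of the forms extended from $C$ \cite{Ran}. (The relevant reduced projective class groups vanish.) Since $L_2(\Z)\to L_2(\Z_2)$ is an isomorphism, the element of order two in $L_4(\Lambda)$ does not map into the summand $L_4(\Z_2)$ of $L_4(R)$.
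\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:arf}]
\emph{Step 1: a closed manifold.} By (S3), the spin structure on $M-\bigcup\inte E_j$ extends over $M_0$, and so over $V$. Fix a spin structure on $T^2\times S^2$ and a disk $D'\subset S^2$. Embed $V$ in $(T^2-D)\times(S^2-D')$ so that its projection to $T^2-D$ is homotopic to $f_X$. By twisting the 1-handles we can make the embedding preserve spin structures.

Let $Z_0=T^2\times S^2-\inte V$. Form $Z$ by attaching a copy $\E_j$ of the trace to $Z_0$ along each $N_j$, and put
\[
Y=W\cup_M Z.
\]
The spin structures match by (S3), so $Y$ is spin. Each $\eta_j$ is null-homotopic in $Z_0-T^2\times D'$, and $\pi_1(Z)=\Z^2$.

Let $s_j\subset\E_j$ be the copy of $s$. Let $e_j$ be the sphere formed by the cocore of $\E_j$ and a null-homotopy of $\eta_j$ in $Z_0-T^2\times D'$. With suitable lifts and orientations, $\lambda(s_i,s_j)=0$ and $\lambda(s_i,e_j)=\delta_{ij}$ over $\Lambda$. These classes are orthogonal to the $\ell_i$ and $d_i$, which lie in $W$.

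We have $\chi(W)=\chi(X)+2r$ and $\chi(Z)=-\chi(X)+2k$, so $\chi(Y)=2r+2k$. Also $b_1(Y)=2$, because $H_1(M;\Q)\to H_1(W;\Q)$ is onto. The $\ell_i$, the $s_j$, and a torus $T^2\times\mathrm{pt}$ in $T^2\times D'$ span an isotropic subspace of dimension $r+k+1=b_2(Y)/2$. Hence $Y$ has signature zero.

\emph{Step 2: the normal map.} Extend $f$ over $Z_0$ by the projection to $T^2$, adjusted on a boundary collar by a homotopy in $T^2-D$. On $\partial\E_j=M_K$ the resulting map is homotopic in $T^2-D$ to
\[
M_K\longrightarrow S^1\xrightarrow{\ \eta_j\ }T^2-D.
\]
By Section~\ref{subsec:infection} it extends over $\E_j-\inte(s_j\times D^2)$ with image in $T^2-D$. Extend it over $s_j\times D^2$ using a null-homotopy $D^2\to T^2$ of $\eta_j$ transverse to $p$.

The fiber of $f\colon Y\to T^2$ over $p$ now consists of $\Sigma$, the sphere $p\times S^2$, and parallel copies of the $s_j$. The number of copies of $s_j$ is congruent to $\area(\eta_j)$ modulo two. By Lemma~\ref{lem:fiber} and the hypothesis on the total area,
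\begin{equation}\label{eq:arf}
\Arf(f^{-1}(p))=\Arf(K).
\end{equation}

Let $f'\colon Y\to D'/\partial D'=S^2$ be the projection on $T^2\times D'$ and constant elsewhere. Then $(f,f')\colon Y\to T^2\times S^2$ has degree one. As $Y$ is spin with signature zero, its Kirby-Siebenmann invariant vanishes and it is stably parallelizable. A framing that induces the spin structure makes $(f,f')$ a normal map. Let $\sigma\in L_4(\Lambda)$ be its surgery obstruction. By (F1) and \eqref{eq:arf}, it remains to prove that $\sigma=0$. By (F2), it is enough to show that the image of $\sigma$ in $L_4(R)$ is extended from $\Z_2$.

\emph{Step 3: a Lagrangian modulo two.} Since $\widetilde Z$ is simply connected,
\[
H_1(Y;R)\cong H_1(Y,Z;R)\cong B.
\]
Do normal surgeries on $q$ circles that normally generate the kernel of $\pi_1(Y)\to\Z^2$. Choose them disjoint from $T^2\times D'$ and from cycles representing the $\ell_i,d_i,s_j,e_j$. Call the result $Y'$, and let $b_1,\dots,b_q$ be the belt spheres. After including some trivial circles, the surgery kernel of $Y'$ is free of rank $\chi(Y')=2(r+k+q)$, and its quadratic form represents $\sigma$.

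Let $(H,\lambda,\mu)$ be the reduction of this form over $R$. Then $H_2(Y';R)$ is the direct sum of $H$ and the torsion module $H_2(T^2\times S^2;R)=\Z_2$. All the classes $\ell_i,d_i,s_j,e_j,b_l$ lie in $H$, because they avoid $T^2\times D'$.

Let $\Phi\colon H\to R^{r+k}\oplus R^q$ be given by intersection with the $\ell_i$, the $s_j$, and the $b_l$. It sends the $d_i$ and $e_j$ to a basis of $R^{r+k}\oplus0$. Let $Y^\circ$ be the exterior of the surgery circles. The exact sequence of $(Y',Y^\circ)$ reads
\[
H_2(Y';R)\to R^q\to B\to0,
\]
where the first map is intersection with the belt spheres. That map kills the torsion summand. So the image of $\Phi$ is $R^{r+k}\oplus\Ker(R^q\to B)$. By Lemma~\ref{lem:pd}, this module is projective of rank $r+k+q$.

Hence $\Ker\Phi$ is a direct summand of $H$ of half rank. It contains the isotropic submodule spanned by the $\ell_i$, $s_j$, and $b_l$. That submodule also has rank $r+k+q$, since $\Phi$ does. As $R$ is a domain, $\lambda$ vanishes on all of $\Ker\Phi$.

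Projective $R$-modules are stably free. So, after adding hyperbolic planes, $H$ has a basis of which one half is a basis of this isotropic summand and the other half is dual to it. Because $\lambda(v,v)=\mu(v)+\overline{\mu(v)}$, we can adjust the second half to be isotropic for $\lambda$ as well. For each basis element $v$ we then have $\mu(v)=\overline{\mu(v)}$. A self-conjugate element of $R$ is congruent to a constant modulo the elements $a-\bar a$. Thus $(H,\lambda,\mu)$ is extended from $\Z_2$, as required.
\end{proof}

\begin{remark}
The spin condition is essential here. For any $K$, the manifold $M_K$ bounds a 4-manifold with fundamental group $\Z$, generated by the meridian, whose intersection form is odd, unimodular, and of signature zero. Gluing it to $V$ as in Proposition~\ref{prop:exist} gives a manifold with classes \eqref{eq:classes} for $h=n$. So the obstructions to solvability in \cite{Cha10}, which do not use spin structures, cannot yield Theorem~\ref{thm:main}~(2).
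\end{remark}

\section{Computation for iterated Bing doubles and two-component links}

\subsection{Towers that isolate one commutator}

Identify $F$ with the fundamental group of a wedge of circles $X_0$, and let $F(x,y)$ be the free group on $x$ and $y$.

\begin{definition}
An element $\eta\in F^{(n)}$, $n\ge1$, has \emph{Bing type $n$} if there are
\begin{enumerate}
\item a tower $X_{n-1}\to\cdots\to X_0$ of connected regular covers whose deck groups are finite abelian $2$-groups, and
\item a surjection $\rho\colon\pi_1(X_{n-1})\to F(x,y)$ that sends one lift of $\eta$ to a conjugate of $[x,y]$ and kills all the other lifts.
\end{enumerate}
\end{definition}

Note that $F^{(j)}\subset\pi_1(X_j)$. So every lift of $\eta$ to $X_{n-1}$ is a null-homologous loop.

Define $w_1=[x_1,x_2]$ and
\[
w_n=w_{n-1}\big([x_1,x_2],[x_3,x_4],\dots,[x_{2^n-1},x_{2^n}]\big).
\]
Then $BD_n(K)=U(\eta,K)$ for a curve $\eta$ that represents $w_n$ \cite[Section 7.1]{Cha10}. Let $\tau$ be the endomorphism of $F(x,y)$ given by
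\[
\tau(x)=[x,y],\qquad\tau(y)=x^2[x,y]x^{-2}.
\]
Part (1) of the next lemma uses the tower of \cite[Section 7]{Cha10}.

\begin{lemma}\label{lem:words}
For every $n\ge1$:
\begin{enumerate}
\item $w_n$ has Bing type $n$;
\item $\tau^n(x)$ has Bing type $n$ in $F(x,y)$, and in any free group with basis containing $x$ and $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both words lie in the $n$th derived subgroup, and the case $n=1$ is clear. Say that a word $w$ \emph{reduces} to a word $w'$ in a free group $F'$ if there are an abelian $2$-cover $X_1\to X_0$, in which all lifts of $w$ are loops, and a surjection $\pi_1(X_1)\to F'$ sending one lift to a conjugate of $w'$ and killing the others. A tower for $w'$ pulls back along this surjection to a tower over $X_1$ with the same property. So it suffices, for $n\ge2$, to reduce each word to its predecessor.

We describe the surjections by labelling some edges of $X_1$ with generators of $F'$ and all other edges with $1$. Such a labelling is onto if the unlabelled edges form a connected spanning subgraph, as they do below.

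(1) Take the cover with group $(\Z_2)^{2^n}$, in which $x_i$ maps to the basis vector $\epsilon_i$. Label by $x_i$ the lift of $x_{2i-1}$ that starts at $0$. The lift of $[x_{2i-1},x_{2i}]$ at a vertex $v$ reads $x_i$ if $v=0$, reads $x_i^{-1}$ if $v=\epsilon_{2i}$, and reads $1$ otherwise. So the lift of $w_n$ at $0$ reads $w_{n-1}$. At any other vertex, at most one argument of $w_{n-1}$ is nontrivial. Since $w_{n-1}$ is a commutator, that lift reads~$1$.

(2) We reduce $\tau(w)$ to $w$, for any $w$ in the commutator subgroup. Take the cover with group $(\Z/8)^2$, a square grid on a torus. Label the edge from $(0,0)$ to $(1,0)$ by $x$, and the edge from $(2,0)$ to $(2,1)$ by $y$. The lift of $\tau(x)$ at $v$ is the unit square with lower left corner $v$. It reads a nontrivial word only for
\[
v\in\{(0,0),\ (0,-1),\ (1,0),\ (2,0)\}.
\]
The lift of $\tau(y)$ at $v$ is conjugate to the square at $v+(2,0)$. It reads a nontrivial word only for
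\[
v\in\{(-2,0),\ (-2,-1),\ (-1,0),\ (0,0)\}.
\]
These sets meet only in $(0,0)$. So the lift of $\tau(w)=w(\tau(x),\tau(y))$ at any other vertex reads $1$. At $(0,0)$ the two arguments read $x$ and $xy^{-1}x^{-1}$, which form a free basis. Composing with an automorphism of $F(x,y)$, we make this lift read $w$.

For a free group with more generators, pull the tower back along the retraction that kills the extra generators.
\end{proof}

\subsection{Exact solvability}

\begin{theorem}\label{thm:general}
Suppose $\eta$ has Bing type $n$, and let $L=U(\eta,K)$. Then $L$ is $(n-0.5)$-solvable. It is $(n)$-solvable if and only if $\Arf(K)=0$, and it is $(n.5)$-solvable if and only if $K$ is algebraically slice.
\end{theorem}

\begin{proof}
The first assertion and the two ``if'' directions follow from Proposition~\ref{prop:exist}.

Suppose $L$ is $(n)$-solvable. Applying Lemma~\ref{lem:cover} along the tower $n-1$ times gives an infected manifold over $X_{n-1}$ with a mod $2$ $(1)$-solution. Its infection curves are the lifts of $\eta$, and they are null-homologous. Take the two cohomology classes given by $\rho$ and the exponent sums of $x$ and $y$. One lift has area $1$ and the others have area $0$. By Proposition~\ref{prop:arf}, $\Arf(K)=0$.

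Suppose $L$ is $(n.5)$-solvable. Extend the tower by the cover $X_n\to X_{n-1}$ associated to
\[
\pi_1(X_{n-1})\xrightarrow{\ \rho\ }F(x,y)\longrightarrow(\Z_2)^2.
\]
Applying Lemma~\ref{lem:cover} $n$ times gives an infected manifold over $X_n$ with a mod $2$ $(0.5)$-solution. The map $\rho$ restricts to a map from $\pi_1(X_n)$ onto the fundamental group of the 1-skeleton of a torus divided into four squares. It sends four lifts of $\eta$ to the boundaries of the squares and kills the rest.

Any four integers with sum zero are the values on these squares of the coboundary of a 1-cochain. So for each $k$ there is a homomorphism $\psi\colon\pi_1(X_n)\to\Z$ with values $k,\,1,\,-k-1,\,0$ on the four lifts, and $0$ on the others. Proposition~\ref{prop:witt} gives $\alpha(k)+\alpha(1)+\alpha(-k-1)=0$. By Lemma~\ref{lem:algebra}, $K$ is algebraically slice.
\end{proof}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:general} and Lemma~\ref{lem:words}~(1).

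\begin{proof}[Proof of Theorem~\ref{thm:half}]
Represent $\tau^{n+1}(x)$ by a curve $\eta$ in the complement of the trivial link of $m$ components. After crossing changes of $\eta$ with itself, it is unknotted in $S^3$. Let $K$ be the trefoil. By Theorem~\ref{thm:general} and Lemma~\ref{lem:words}~(2), the boundary link $U(\eta,K)$ is $(n.5)$-solvable but not $(n+1)$-solvable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torsion}]
Let $K_a$, $a\ge1$, be the amphichiral knots of \cite[Section 5.1]{Cha10}. The knot $K_1$ is the figure eight knot, and $|\Delta_{K_a}(-1)|=4a^2+1$. Each $BD_n(K_a)$ is 2-torsion by \cite[Lemma 7.1]{Cha10}.

The number $4a^2+1$ is not a square, so $K_a$ is not algebraically slice. It is congruent to $5$ modulo $8$ for odd $a$ and to $1$ for even $a$, so $\Arf(K_a)\equiv a\pmod2$. Apply Theorem~\ref{thm:main}, using odd $a$ when $h=n-0.5$ and even $a$ when $h=n$.
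\end{proof}

\section{Gropes of arbitrary class bounded by boundary links}\label{sec:grope}

In this section surfaces are smooth. A \emph{half-grope} is built in stages. Each stage is a union of connected surfaces with one boundary circle each, and the next stage is attached along half of a symplectic basis of circles. We call these circles the \emph{active curves} of the stage. A half-grope with $k$ stages has class $k+1$. A stage is \emph{framed} if its normal Euler number, relative to the framing that the previous stage induces on its boundary, is zero on each component. A component that is a disk may always be given a trivial handle.

We use the standard operations of twisting, pushing down, and tubing from \cite[Chapters 1 and 2]{FQ}.

\begin{proof}[Proof of Theorem~\ref{thm:grope}]
\emph{The first stage.} Place disjoint connected Seifert surfaces for the components of $L$ in the sphere of radius $\frac12$ in $B^4$, and join them to $L$ by radial collars. Call the result $S$. Each component of $L$ has Arf invariant zero. So we can choose a symplectic basis of circles $a_i,b_i$ for $S$ in which every $a_i$ has even self-linking for the Seifert form. The $a_i$ are the active curves of $S$.

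Near these circles, identify a tubular neighborhood of $S$ with $S\times D^2$, using the normal direction in the sphere and the radial direction. A circle on $S$ pushed radially inward lies in the open ball of radius $\frac12$, which is disjoint from $S$. So the pushoffs of both $a_i$ and $b_i$ are null-homotopic in $B^4-S$.

For small $\varepsilon$, let $T_i(\varepsilon)=b_i\times S^1_\varepsilon$, where $S^1_\varepsilon\subset D^2$ is the circle of radius $\varepsilon$. These tori are embedded in $B^4-S$ with trivial normal bundles, and are disjoint for distinct pairs $(i,\varepsilon)$. Each has a symplectic basis consisting of a meridian of $S$ and a pushoff of $b_i$.

Suppose surfaces $A_j$ are attached to $S$ along the $a_j$ by inward radial collars and are otherwise disjoint from $S$. For sufficiently small $\varepsilon$, the torus $T_i(\varepsilon)$ meets $A_i$ in one point and misses the other $A_j$. This gives the following operation.

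\begin{enumerate}
\item[($*$)] If a sheet $P$ meets $A_i$ at an interior point, tube $P$ into a new torus $T_i(\varepsilon)$ along an arc in $A_i$ from that point to $A_i\cap T_i(\varepsilon)$.
\end{enumerate}

The operation removes the intersection point. It creates no new intersections, provided that $\varepsilon$ is small and that the arc avoids the other singular points and attaching curves on $A_i$. It does not change the normal Euler number of $P$. It adds a handle to $P$, and we declare the pushoff of $b_i$ on this handle to be active. The key point is that this active curve is null-homotopic in $B^4-S$.

\emph{The second stage.} Attach immersed disks $A_i$ to the $a_i$ in the inner ball. The relative normal Euler number of $A_i$ is congruent modulo two to the self-linking of $a_i$. It is therefore even, and interior twists make it zero.

Remove all intersections and self-intersections of the $A_i$ by ($*$), using disjoint arcs and distinct values of $\varepsilon$. We obtain disjoint framed embedded surfaces, still denoted by $A_i$, whose interiors miss $S$. Their active curves are null-homotopic in $B^4-S$.

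\emph{The higher stages.} Suppose we have disjoint framed embedded half-gropes with $k\ge2$ stages, and that the active curves of stage $k$ are null-homotopic in $B^4-S$. Attach immersed disks in $B^4-S$ to these curves, in general position. Frame the disks by boundary twists. This creates intersections with stage $k$, but none with $S$, because $k\ge2$.

Regard the new disks as stage $k+1$. An intersection of a new disk with stage $j$, where $3\le j\le k+1$, can be pushed down by a finger move along an arc in stage $j$ to its boundary. The point is replaced by two intersections with stage $j-1$, and Euler numbers are unchanged. The arc can avoid the active curves, since they do not separate. Repeating this, we make the new disks disjointly embedded, with interiors meeting only the second stage surfaces $A_i$.

Now remove the remaining intersections by ($*$). Use arcs that avoid the active curves of the $A_i$, and tori so close to $S$ that they meet nothing except the collars of the $A_i$. The new disks become disjoint framed embedded surfaces whose interiors miss all earlier stages. Their active curves are again pushoffs of the $b_i$, so they are null-homotopic in $B^4-S$. This completes the induction.

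Thus $L$ bounds disjoint framed embedded gropes of every class. By \cite[Theorem 1]{Sch06}, disjoint embedded gropes of class $k+1$ in a simply connected 4-manifold yield a framed Whitney tower of order $k$ with the same boundary. Finally, $BD_n(K)$ is a boundary link with unknotted components when $n\ge1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:arf}]
The invariant $\Arf_k$ is defined on the kernel $\mathsf K_{4k-2}$ of the Milnor invariant on the graded group of order $4k-2$ of the twisted Whitney tower filtration \cite[Definition 1.15]{CST12}. A link represents zero in this group exactly when it bounds a twisted Whitney tower of order $4k-1$.

By \cite[Sections 1.5 and 6.1]{CST14}, the group $\mathsf K_{4k-2}$ is generated by boundary links, obtained from the figure eight knot by iterated Bing doubling and band sums. For $k\ge2$ these links bound twisted Whitney towers of order at least $6$. Their components therefore have Arf invariant zero, since $\Arf_1$ obstructs order $3$. By Theorem~\ref{thm:grope} they bound Whitney towers of all orders. So $\mathsf K_{4k-2}=0$ for $k\ge2$.

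The second assertion now follows from the classification in \cite[Corollary 1.16]{CST12}.
\end{proof}

\end{document}
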